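\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\ga}{\mathfrak a}
\newcommand{\gl}{\mathfrak l}
\newcommand{\gs}{\mathfrak g}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\At}{\operatorname{At}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}

\title{Semistable bundles on general rational curves and syzygy bundles of branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
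We prove a restriction theorem of Mehta--Ramanathan type for rational curves: a vector bundle that is semistable with respect to the class of a free rational curve becomes trivial, up to a twist, on a free rational curve in a multiple of this class. If the bundle of traceless endomorphisms is stable, we obtain a balanced restriction in every large multiple. As an application we prove the conjecture of Bujokas and Patel that all syzygy bundles of a general branched cover of $\PP^1$ of large genus are balanced.
\end{abstract}

\maketitle

\centerline{\sc Introduction}

\bigskip

Let $X$ be a smooth complex projective variety. We study the splitting of a vector bundle on $X$ along a general rational curve of high degree. A nonconstant map $f:\PP^1\to X$ is a {\it free curve} if $f^*T_X$ is globally generated. We fix the numerical class $\alpha$ of a free curve and define $\alpha$-stability and $\alpha$-semistability by the slope $c_1(\E)\cdot\alpha/\rk\E$. Bundles may be defined only on a {\it big} open subset $X^\circ\subset X$, i.e., outside codimension two, so torsion-free sheaves are included. A bundle on $\PP^1$ is semistable iff it is isomorphic to $\OO(e)^r$. It is {\it balanced} if the degrees of its line summands differ by at most one.

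The theorem of Mehta and Ramanathan \cite{MR} says that semistability survives restriction to general complete intersection curves of high degree. The genus of these curves grows with the degree. For rational curves the basic result is the Grauert--M\"ulich theorem, which only bounds the gaps in the splitting type. It was extended to families of free curves by Patel, Riedl and Tseng \cite{PRT}. Lehmann, Riedl and Tanimoto \cite{LRT} used it to show that the Harder--Narasimhan filtration on a general free curve approximates the one on $X$. To our knowledge, semistability of the restriction has been known only in special cases. For example, Ran \cite{Ran} considered the question on $\PP^n$ and treated rank two, exterior powers of the tangent bundle, and bundles balanced on a general line. We answer it in general.

\begin{thm}\label{main}
Let $\E_1,\ldots,\E_l$ be $\alpha$-semistable bundles on $X^\circ$. Then for some $N\ge1$ there is a free curve $f:\PP^1\to X^\circ$ of class $N\alpha$ such that every $f^*\E_i$ is semistable.
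\end{thm}

Conversely, a bundle that is semistable on one such curve is $\alpha$-semistable, as one sees by restricting a subsheaf to a general deformation of the curve. Applied to the Harder--Narasimhan factors of any bundle $\E$, the theorem gives a curve on which the filtration of $\E$ restricts {\it exactly} to that of $f^*\E$. On $\PP^n$ it says that a semistable bundle is trivial up to a twist on the general rational curve of every sufficiently divisible degree.

Divisibility is needed even when $c_1=0$: the bundle $S^2T_{\PP^2}(-3)$ is not trivial on any rational curve of odd degree. Our second result shows that this happens only in the presence of extra structure. Write $\End_0\E$ for the bundle of traceless endomorphisms.

\begin{thm}\label{large}
Let $\E$ be an $\alpha$-semistable bundle on $X^\circ$. Let $\gs\subset\End_0\E$ be either all of $\End_0\E$, or the orthogonal or symplectic Lie algebra of a nondegenerate form on $\E$ with values in a line bundle. Assume that $\gs$ is $\alpha$-stable. Then for every sufficiently large $N$ there is a free curve $f:\PP^1\to X^\circ$ of class $N\alpha$ with $H^1(f^*\gs)=0$. In particular, if $\gs=\End_0\E$ then $f^*\E$ is balanced.
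\end{thm}

\begin{cor}\label{KE}
Let $X$ be a K\"ahler--Einstein Fano manifold of Picard number one. Then $T_X$ is semistable on some free curve. If $X$ is not a Hermitian symmetric space, then for every large $N$ the bundle $T_X$ is balanced on some free curve of class $N\alpha$.
\end{cor}

Such curves take the largest possible number of fixed points of $\PP^1$ to general points of $X$. For general Fano hypersurfaces, curves with balanced $T_X$ were constructed by Mioranci \cite{Mio}.

Our last result concerns a simply branched cover $C\to\PP^1$ of degree $d\ge4$ and genus $g$. The resolution of $C$ in its relative canonical embedding involves {\it syzygy bundles} $N_1,\ldots,N_{d-3}$ on $\PP^1$. Bujokas and Patel \cite{BP} conjectured that they are balanced for a general cover when $g\gg d$. They proved this for $N_1$, and for all $N_i$ when $g\equiv1\bmod d$.

\begin{thm}\label{BP}
For every $d\ge4$ and all sufficiently large $g$, all syzygy bundles of a general cover of $\PP^1$ of degree $d$ and genus $g$ are balanced.
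\end{thm}

The method bears some resemblance to Polishchuk's computation of triple Massey products on cycles of projective lines \cite{P}. For a bundle without cohomology the residue map is invertible, and he studies the kernel $\ev_{y'}\circ\Res_y^{-1}$. There are two parallels. First, on a curve assembled from projective lines, invertibility of the residue map is a problem of linear algebra governed by the splitting types of the components. We use combs and solve a similar problem in Theorem \ref{hecke}. Second, a Laurent coefficient of the kernel (in \cite{P}, the classical $r$-matrix) carries Lie-theoretic information about the whole solution. For us such coefficients span a subsheaf of the Atiyah algebra, whose vertical part is an analogue of the holonomy algebra of Balaji and Koll\'ar \cite{BK}. The Yang--Baxter equations themselves play no role. We work only in characteristic zero and give no explicit bounds on $N$ or $g$.

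Sections \ref{mod-sec} and \ref{comb-sec} treat the linear algebra and the smoothing of combs. In section \ref{filt-sec} we show that the filtrations cut out by general curves of high degree form a semistable collection, and deduce Theorem \ref{main}. Theorem \ref{large} and Corollary \ref{KE} are proved in section \ref{ker-sec}, and Theorem \ref{BP} in section \ref{syz-sec}.

\section{Modifications of a trivial bundle at general points}\label{mod-sec}

Let $W$ be a vector space of dimension $r$. By a filtration we mean a finite decreasing filtration $F=(F^p)_{p\in\mathbb Z}$, and we set $\deg F=\sum_p p\dim F^p/F^{p+1}$. As in \cite{FW}, a collection $\Phi=(F_1,\ldots,F_s)$ is {\it semistable} if
$$\frac{\sum_j\deg(F_j|_V)}{\dim V}\le\frac{\sum_j\deg F_j}{r}\qquad\text{for all }0\ne V\subset W.$$

Given distinct points $y_1,\ldots,y_s\in\C$, let $E(\Phi,y)$ be the bundle on $\PP^1$ that agrees with $W\otimes\OO$ away from these points and has stalk
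$$\sum_p(z-y_j)^{-p}F_j^p\otimes\OO_{y_j}$$
at $y_j$. Its degree is $\sum_j\deg F_j$. A subspace $V\subset W$ gives an exact sequence
\begin{equation}\label{exact}
0\to E(\Phi|_V,y)\to E(\Phi,y)\to E(\Phi|_{W/V},y)\to0.
\end{equation}
Any two filtrations are split by a common basis. Hence, for $s=2$,
\begin{equation}\label{two}
E(\Phi,y)\simeq\bigoplus\OO(a_i+a_i'),
\end{equation}
where $a_i,a_i'$ are the weights of the basis vectors.

Call $\Phi$ {\it good} if $E(\Phi,y)$ is semistable for some $y$, and hence for general $y$. We write $N\Phi$ for the collection $\Phi$ repeated $N$ times.

\begin{lem}\label{add}
The union of two good collections is good.
\end{lem}

\begin{proof}
Let $E(\Phi,y)\simeq\OO(e)^r$, and let $E(\Psi,y')$ be semistable. After a translation the points $y_j'$ lie outside the closed unit disc. The bundle $E(\Phi,y)$ has a frame $Y(z)$ over $\C$ with $Y(z)=z^{-e}(1+O(1/z))$ at infinity. Then $Y_t(z)=t^{-e}Y(z/t)$ is a frame of $E(\Phi,ty)$. Near the unit circle it is holomorphic in $t$ up to $t=0$, where it equals $z^{-e}$.

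Glue the trivial bundle on the disc to $E(\Psi,y')$ on its exterior by means of $Y_t$. For small $t\neq0$ we get the modification along $\Phi\cup\Psi$ at the points $(ty,y')$. For $t=0$ we get $E(\Psi,y')\otimes\OO(e)$. It remains to use that semistability is open.
\end{proof}

\begin{thm}\label{hecke}
If $\Phi$ is semistable, then $N\Phi$ is good for all sufficiently divisible $N$.
\end{thm}

\begin{proof}
We use induction on $r$, the case $r=1$ being trivial. Consider the cone of all $w\in\mathbb R_{\ge0}^s$ satisfying
\begin{equation}\label{cone}
\sum_j w_j\Bigl(\frac{\deg F_j|_V}{\dim V}-\frac{\deg F_j}{r}\Bigr)\le0\qquad\text{for all }0\ne V\subsetneq W.
\end{equation}
Only finitely many different inequalities occur, so the cone is rational polyhedral. It contains $(1,\ldots,1)$. By Lemma \ref{add} it suffices to treat an integral vector $w$ on an extremal ray, i.e., the collection $\Phi_w$ in which $F_j$ is repeated $w_j$ times.

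We claim that equality holds in \eqref{cone} for some $V$. Otherwise the cone coincides with $\mathbb R^s_{\ge0}$ near $w$, so $w$ has just one nonzero coordinate. But a single filtration is semistable only if it has one jump, and then equality holds for every $V$.

For this $V$ the collections $\Phi_w|_V$ and $\Phi_w|_{W/V}$ are semistable of the same slope. By induction a common multiple of them is good. For general $y$ the outer terms of \eqref{exact} are then direct sums of copies of the same $\OO(e)$. Hence so is the middle term.
\end{proof}

\section{Bundles on smoothings of combs}\label{comb-sec}

We use the standard properties of free curves \cite[II.3]{K}. They form a smooth open subset of $\Hom(\PP^1,X)$, on which the evaluation map is smooth. A general member of a component misses any given subset of codimension two, and any given prime divisor of degree zero on it.

Fix finitely many bundles on $X^\circ$, always including $T_X$. Call a free curve $h$ in $X^\circ$ {\it typical} if their splitting types are constant near $h$. Typical curves are open and dense in every component. If $h(\infty)=x$, a bundle $\E$ determines a filtration $F_h$ of $\E_x$: the subspace $F_h^p$ is the fibre at $\infty$ of the sum of the summands $\OO(a)\subset h^*\E$ with $a\ge p$.

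\begin{lem}\label{glue}
Let $h_1,\ldots,h_s$ be typical curves with $h_j(\infty)=x$, and let $y_1,\ldots,y_s\in\C$ be distinct. There are free curves $f_t:\PP^1\to X^\circ$ of class $\sum[h_j]$, defined for small $t\ne0$, with the following property. For each of the fixed bundles $\E$, the bundles $f_t^*\E$ extend to a holomorphic family whose fibre at $t=0$ is $E(F_{h_1},\ldots,F_{h_s};y)$.
\end{lem}

\begin{proof}
Choose local coordinates on $X$ centred at $x$. Since evaluation is smooth, $h_j$ belongs to a holomorphic family $h_{j,p}$, with $p$ in a small ball, such that $h_{j,0}=h_j$ and $h_{j,p}(\infty)=p$. For large $w$ write
$$h_{j,p}(w)=p+w^{-1}R_j(p,w^{-1}).$$
Choose $\rho$ so that the discs $|z-y_j|\le2\rho$ are disjoint. We look for bounded holomorphic functions $p_j$ on $|z-y_j|<2\rho$ and $q$ outside the discs $|z-y_j|\le\rho$, with $q(\infty)=0$, such that
\begin{equation}\label{match}
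q-p_j=\frac{t}{z-y_j}\,R_j\Bigl(p_j,\frac{t}{z-y_j}\Bigr)\qquad\text{on }\rho<|z-y_j|<2\rho .
\end{equation}
By Laurent decomposition, the map $(q,p_1,\ldots,p_s)\mapsto(q-p_j)_j$ is an isomorphism onto the Banach space of bounded holomorphic functions on these annuli. The implicit function theorem gives a solution that is holomorphic in $t$ and vanishes at $t=0$. By \eqref{match}, the maps $q(z)$ and $h_{j,p_j(z)}((z-y_j)/t)$ glue to a map $f_t:\PP^1\to X^\circ$.

Trivialize $\E$ near $x$. As $h_j$ is typical, $h_{j,p}^*\E\simeq\bigoplus\OO(a_i)$ holomorphically in $p$. Thus this bundle has a frame $\sigma_i(p,w)$ over $w\in\C$ such that near $w=\infty$
$$\sigma_i=w^{-a_i}\tau_i(p,w^{-1}),$$
where the $\tau_i$ form a holomorphic frame. The vectors $\tau_i(0,0)$ split $F_{h_j}$, with weights $a_i$. The sections $t^{-a_i}\sigma_i$ give a frame of $f_t^*\E$ on the $j$-th disc, and on the $j$-th annulus they equal
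$$(z-y_j)^{-a_i}\,\tau_i\bigl(p_j(z),\,t/(z-y_j)\bigr).$$
These transition functions are holomorphic at $t=0$, where they define the required modification.

The same computation for line bundles gives the class of $f_t$. For $T_X$ all weights are nonnegative, so the modification contains the trivial bundle and is globally generated. Hence $f_t$ is free.
\end{proof}

\section{Filtrations associated with general free curves}\label{filt-sec}

The first lemma is a standard use of combs (cf.\ \cite{LRT}).

\begin{lem}\label{irred}
For arbitrarily large $m$ there is a component $M$ of the space of free curves of class $m\alpha$ such that the general fibre of $\ev_\infty:M\to X$ is irreducible.
\end{lem}

\begin{proof}
Multiple covers give a component $M_0$ of free curves of any class $m_0\alpha$. Let $c$ be the number of components of its general fibre over $X$. Consider one-pointed stable maps of genus zero and class $2cm_0\alpha$ whose nonconstant components are free. They form a smooth stack, smooth over $X$, in which irreducible curves are dense \cite[II.7]{K}.

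For general $x$, take the combs whose handle carries the marked point and is contracted to $x$, and which have two teeth from each component of the fibre of $M_0$. They form an irreducible family, both for fixed $x$ and as $x$ varies. So they lie in one component of the stack, and they single out one component of its fibre over $x$. This is a rational section of the irreducible generically finite cover of $X$ that parametrizes components of fibres. That cover therefore has degree one. Now pass to parametrized curves.
\end{proof}

The next statement is the main step. We apply the Grauert--M\"ulich argument not to $f^*\E$ itself, but to its modification along a given subsheaf at general points.

\begin{prop}\label{position}
Let $\E$ be $\alpha$-stable of rank $r$, and let $M$ be as in Lemma \ref{irred} with $m\ge r^5$. Let $\V\subset\E$ be a nonzero saturated subsheaf. Then for general $f\in M$ and $x=f(\infty)$,
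$$\frac{\deg(F_f|_{\V_x})}{\rk\V}\le\frac{\deg F_f}{r}.$$
\end{prop}

\begin{proof}
Set $\mathcal Q=\E/\V$, $q=\rk\mathcal Q$ and $k=r^3$. For general $b=(f,y_1,\ldots,y_k)\in M\times(\PP^1)^k$ put
$$E_b=\ker\Bigl(f^*\E\to\bigoplus_j\mathcal Q_{f(y_j)}\Bigr).$$
Let $B$ be a dense open set of such $b$, invariant under reparametrization, on which the splitting type of $E_b$ is constant. The $E_b$ form a bundle $E\subset\ev^*\E$ on $B\times\PP^1$.

{\it Step 1. Consecutive degrees in the splitting of $E_b$ differ by at most one.} Otherwise there is a step $G\subset E$ of the relative Harder--Narasimhan filtration with
\begin{equation}\label{vanish}
\Hom(G_b,(E_b/G_b)\otimes\OO(1))=0 .
\end{equation}
Sections of $\ev^*\E$ can be differentiated along the fibres of $\ev$. For fixed $z$, the tangent space at $b$ to the fibre of $\ev_z:B\to X$ is spanned by vectors of two kinds.

The first kind is $\xi(z)=(z'-z)\,v(z')\in H^0(f^*T_X)$, where $v\in H^0(f^*T_X(-1))$ and $z'$ is the coordinate on the curve. As $z$ varies, $\xi$ is a section of $T_bB\otimes\OO(1)$. It kills the functions $z-y_j$, so differentiation along $\xi$ preserves $E$. It induces a homomorphism $G_b\to(E_b/G_b)\otimes\OO(1)$.

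The second kind is $\partial/\partial y_j$. Differentiation along it produces at most a simple pole at $y_j$, so it induces a homomorphism $G_b\to(E_b/G_b)(y_j)$.

All these homomorphisms vanish by \eqref{vanish}. Hence the subspace $G_{b,z}\subset\E_{f(z)}$ is generically constant on the fibres of $\ev_z$, which are irreducible. By invariance under reparametrization it depends only on the point $f(z)$. So there is a proper nonzero saturated subsheaf $\mathcal G\subset\E$ such that $G_b\subset f^*\mathcal G$ is a subsheaf of full rank for general $b$. Writing $\mu$ for slopes on $\PP^1$, we get
$$\mu(f^*\mathcal G)\ge\mu(G_b)>\mu(E_b)\ge\mu(f^*\E)-k .$$
But stability gives $\mu(f^*\mathcal G)\le\mu(f^*\E)-m/r^2$. This contradicts $m\ge kr^2$.

{\it Step 2.} By Step 1, every subsheaf of $E_b$ has slope at most $\mu(E_b)+r-1$. Let $F\subset f^*\E$ be a nonzero step of the Harder--Narasimhan filtration, and let $q_F$ be the generic rank of $F\to f^*\mathcal Q$. We have
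$$\mu(F)\ge\mu(f^*\E),\quad\deg(F\cap E_b)=\deg F-kq_F,\quad\deg E_b=\deg f^*\E-kq .$$
Therefore
$$\frac qr-\frac{q_F}{\rk F}\le\frac{r-1}{k}<\frac1{r^2}.$$
The left side, if positive, is at least $1/r^2$. So it is not positive. Equivalently,
$$\frac{\dim(F_f^p\cap\V_x)}{\rk\V}\le\frac{\dim F_f^p}{r}\qquad\text{for all }p.$$
Summing over $p$ gives the assertion.
\end{proof}

Let $Z$ be an irreducible variety parametrizing filtrations of a fixed type on an $r$-dimensional space $W$. Write $\delta(V)$ for the value of $\deg(F|_V)$ at a general $F\in Z$. Since
$$\delta(V+V')+\delta(V\cap V')\ge\delta(V)+\delta(V'),$$
there is a unique largest subspace $V_{\max}$ maximizing $\delta(V)/\dim V$.

\begin{lem}\label{finite}
If $V_{\max}=W$, then for $s\gg0$ a general $s$-tuple of members of $Z$ is semistable.
\end{lem}

\begin{proof}
Suppose that a proper subspace $V$ attains the maximum. The induced families on $V$ and $W/V$ satisfy the same hypothesis, so we conclude by induction, since an extension of semistable collections of equal slope is semistable.

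Otherwise $\delta(V)\le\delta(W)\dim V/r-1/r$ for all proper nonzero $V$. For each $V$, the members $F$ with $\deg(F|_V)>\delta(V)$ form a proper closed subset of $Z$. Grassmannians of $W$ have dimension less than $r^2$. Hence, for a general tuple, every $V$ has fewer than $r^2$ such members. Their total excess is bounded independently of $s$, while the total deficit is at least $s/r$.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
After shrinking $X^\circ$, each $\E_i$ is an iterated extension of $\alpha$-stable bundles of the same slope. So we may assume that all $\E_i$ are stable. Choose $M$ as in Lemma \ref{irred}, with $m\ge(\rk\E_i)^5$ for all $i$.

For general $x$, the typical curves $h\in M$ with $h(\infty)=x$ form an irreducible variety $Z_x$, which parametrizes filtrations of $(\E_i)_x$. The corresponding subspace $V_{\max}$ depends constructibly on $x$. Hence for general $x$ it is the fibre of a saturated subsheaf of $\E_i$. Proposition \ref{position} shows that this subsheaf is all of $\E_i$.

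By Lemma \ref{finite} there are $h_1,\ldots,h_s\in Z_x$ whose filtrations form a semistable collection for every $i$. By Theorem \ref{hecke} a common multiple of these collections is good. Apply Lemma \ref{glue} to the curves $h_j$, repeated accordingly, and to general points $y$. Semistability is open, so every $f_t^*\E_i$ is semistable for small $t$. \qed

\section{The residue kernel and curves of large degree}\label{ker-sec}

Let $\E$ be $\alpha$-semistable of rank $r$, and let $P\to X^\circ$ be its bundle of projective frames. The Atiyah algebra $\At=T_P/\mathrm{PGL}_r$ fits into an exact sequence
\begin{equation}\label{atiyah}
0\to\End_0\E\to\At\to T_X\to0 .
\end{equation}
Call a free curve $g$ {\it trivializing} if its class is a multiple of $\alpha$ and $g^*\E\simeq\OO(e)^r$. Such curves exist by Theorem \ref{main}.

For a trivializing curve the bundle $E=g^*\E(-e-1)$ has no cohomology. So $\Res_y:H^0(E(y))\to E_y$ is invertible, once a local coordinate is chosen. As in \cite{P}, form the kernel
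$$\ev_{y'}\circ\Res_y^{-1}=\frac{1}{y'-y}+r_0(y)+O(y'-y),$$
where the expansion is taken in a local frame of $\E$. Up to a scalar, the kernel is the identification of fibres given by a trivialization of $g^*\E(-e)$. Such a trivialization lifts $g$ to a curve $\tilde g$ in $P$. The velocity of $\tilde g$ at $y$ is the pair formed by $g'(y)$ and by $r_0(y)$ modulo scalars. It is a vector $\theta_g(y)\in\At_{g(y)}$.

Let $\ga_x\subset\At_x$ be the span of the vectors $\theta_g(\infty)$, taken over all trivializing curves with $g(\infty)=x$ that are typical for $\E$ and $\At$.

\begin{lem}\label{span}
For general $x$ the spaces $\ga_x$ are the fibres of a saturated subsheaf $\ga\subset\At$. There is a component of the space of trivializing curves whose general member $g$ has $g^*\ga$ ample and $g^*(\At/\ga)$ trivial.
\end{lem}

\begin{proof}
For trivializing $g$, the bundle $g^*\At=\tilde g^*T_P$ is globally generated by \eqref{atiyah}. Let $A_g$ be the sum of its summands of positive degree. The velocity of $\tilde g$ lies in $A_g$, since $T_{\PP^1}$ has degree two. The deformations of $\tilde g$ that fix $\tilde g(\infty)$ are unobstructed and project to trivializing curves. To first order they move the velocity at $\infty$ through the whole fibre $A_{g,\infty}$. Hence $\ga_x$ is the sum of the spaces $A_{g,\infty}$.

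Choose a typical $g$ with $\rk A_g$ maximal. Let $g_1$ be another typical trivializing curve with $g_1(\infty)=g(\infty)=x$. Lemma \ref{glue} produces from $g$ and $g_1$ a trivializing curve. By \eqref{two} and semicontinuity, the ample part of $\At$ on its general deformation has rank at least $\dim(A_{g,\infty}+A_{g_1,\infty})$. So $A_{g_1,\infty}\subset A_{g,\infty}$, and $\ga_x=A_{g,\infty}$.

This applies to every typical member of the component of $g$. Thus the $\ga_x$ define a saturated subsheaf, and $g^*\ga=A_g$ for general $g$ in this component.
\end{proof}

\noindent{\it Proof of Theorem \ref{large}.}
Fix a general $g$ as in Lemma \ref{span}, and set $\gl=\ga\cap\End_0\E$. Consider the map
$$\End_0\E\to\At/\ga .$$
Its kernel is $\gl$, and its cokernel $\mathcal N$ is the quotient of $T_X$ by the image of $\ga$. Along $g$ it is a map of trivial bundles, so it has constant rank there, and $g^*\gl$ and $g^*\mathcal N$ are trivial. Any divisor on which the rank drops is disjoint from $g$. Therefore it is also disjoint from every general free curve whose class is a multiple of $\alpha$.

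Next, $\gl\subset\gs$. Indeed, $\gs$ is a direct summand of $\End_0\E$, and the reduction of the structure group gives a subbundle of $\At$ with quotient $\End_0\E/\gs$. This quotient is trivial on $g$, so the ample bundle $g^*\ga$ maps to zero in it. Since $\gl$ and $\gs$ have slope zero and $\gs$ is stable, either $\gl=0$ or $\gl=\gs$.

Suppose that $\gl=0$. Let $f$ be a general free curve of class $N\alpha$. The bundle $f^*\mathcal N$ is globally generated of degree zero, hence trivial. So $df:\OO(2)\to f^*T_X$ lands in the kernel of $f^*T_X\to f^*\mathcal N$, which is $f^*\ga$. This lift to $f^*\At$ is a connection on $f^*P$. Hence $f^*P$ is trivial and $H^1(f^*\gs)=0$.

Suppose that $\gl=\gs$. Let $N_0\alpha$ be the class of $g$, and add $\ga$ to the list of fixed bundles. For $1\le j\le N_0$ choose a component of free curves of class $j\alpha$. Let $-c$ be a lower bound for the degrees of the summands of $\ga$ on their typical members. On a general deformation of a $k$-fold cover of $g$, all summands of $\ga$ have degree at least $k$.

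Glue such a deformation to a curve of class $j\alpha$ at a general point of $X$, using Lemma \ref{glue}. By \eqref{two}, for $k\ge c$ we get a free curve $f$ of class $(j+kN_0)\alpha$ with
$$H^1(f^*\ga)=0 .$$
Every large $N$ has the form $j+kN_0$. We may replace $f$ by a typical deformation.

The connecting map $H^0(f^*T_X)\to H^1(f^*\End_0\E)$ of \eqref{atiyah} is the Kodaira--Spencer map of the family of pull-backs of $\E$. It vanishes, because this family is locally constant near $f$. Hence the composition
$$H^1(f^*\gs)\to H^1(f^*\End_0\E)\to H^1(f^*\At)$$
is injective. But it factors through $H^1(f^*\ga)=0$. \qed

\medskip

\noindent{\it Proof of Corollary \ref{KE}.}
Let $n=\dim X$. The class $\alpha$ is proportional to $(-K_X)^{n-1}$. By the Kobayashi--L\"ubke theorem \cite{Kob}, a Hermite--Einstein bundle is an orthogonal direct sum of stable bundles of the same slope. So Theorem \ref{main} applies to $T_X$.

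The manifold $X$ is simply connected, is not a product, and has nonzero Ricci curvature. If it is not symmetric, Berger's theorem \cite{Ber} shows that its holonomy group is $U(n)$. This group acts irreducibly on traceless matrices. Hence the Hermite--Einstein bundle $\End_0T_X$ is stable, and Theorem \ref{large} applies. \qed

\section{Syzygy bundles of branched covers}\label{syz-sec}

Let $W$ be the irreducible representation of $S_d$ with partition $\lambda$. Let $\pi:\tilde C\to\PP^1$ be the $S_d$-closure of a simply branched cover of degree $d$, and set
$$W_C=(\pi_*\OO_{\tilde C}\otimes W)^{S_d}.$$
We use two published results.

(a) (Castryck, Vermeulen and Zhao \cite{CVZ}.) For $1\le i\le d-3$, the syzygy bundle $N_i$ has the splitting type of the dual of $W_C$ for $\lambda=(d-i-1,2,1^{i-1})$. Its rank is $\frac{i(d-2-i)}{d-1}\binom{d}{i+1}$.

(b) (Marin \cite{Mar}.) Suppose that $\lambda$ is not a hook. Let $\gs_0\subset\End W$ be the derived algebra of the Lie algebra generated by the transpositions. If $\lambda$ is not self-conjugate, then $\gs_0=\mathfrak{sl}(W)$. If $\lambda$ is self-conjugate, then $\gs_0$ is the Lie algebra of the equivariant form $W\otimes W\to\mathrm{sgn}$. This form is symmetric iff $(d-b)/2$ is even, where $b$ is the length of the diagonal of $\lambda$; otherwise it is skew.

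The partition in (a) is self-conjugate only for $d=2i+2$. In that case $(d-b)/2=i$. If $i$ is even, the rank $i^2\binom{2i+2}{i+1}/(2i+1)$ is divisible by $8$. In particular, $\gs_0$ is simple for all the partitions in (a).

Let $X$ be the Hilbert scheme of $d$ points on $\PP^2$. Let $X^\circ$ consist of the subschemes supported at $d$ or $d-1$ points. Ordering the points gives an $S_d$-cover $Y\to X^\circ$, branched along a divisor $\Delta$ with transpositions as inertia. Let $\W$ be the bundle of invariants in the direct image of $\OO_Y\otimes W$. A curve $f$ transversal to $\Delta$ defines a simply branched, possibly disconnected, cover $C\to\PP^1$, and $f^*\W=W_C$.

In the self-conjugate case $\W$ inherits a form with values in a line bundle. It is nondegenerate along $\Delta$, because the two eigenspaces of a transposition are isotropic and dual to each other. Let $\gs\subset\End_0\W$ be the bundle with general fibre $\gs_0$ as in Theorem \ref{large}.

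Take a general $x\in X$ and order its points, so that $\W_x=W$. For a transposition $\sigma$, let the two corresponding points move in a base-point-free pencil of degree two on the line joining them, and keep the other points fixed. This gives a curve $h_\sigma$ through $x$. These curves cover $X$, so the general one is free. Let $\alpha$ be its class; then $\alpha\cdot\Delta=2$. In terms of the eigenspaces of $\sigma$,
$$h_\sigma^*\W=(W^+\otimes\OO)\oplus(W^-\otimes\OO(-1)).$$

\begin{lem}\label{stab}
For every $\lambda$ the bundle $\W$ is $\alpha$-semistable. For the partitions in {\rm(a)} the bundle $\gs$ is $\alpha$-stable.
\end{lem}

\begin{proof}
Give $W$ an invariant Hermitian metric. The filtration $F_\sigma$ defined by $h_\sigma$ is the eigenvalue filtration of a Hermitian operator $H_\sigma$. This operator is $(\sigma-1)/2$ on $W$ and $\operatorname{ad}(\sigma)/2$ on $\gs_0$.

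Let $\mathcal S$ be a subsheaf of $\W$ or $\gs$, with fibre $S$ at $x$. Write $\Pi$ for orthogonal projections. Then
$$c_1(\mathcal S)\cdot\alpha\le\deg(F_\sigma|_S)\le\tr(H_\sigma\Pi_S).$$
The first inequality holds for any subsheaf of a bundle on $\PP^1$. The second follows from $\dim(F^p\cap S)\le\tr(\Pi_{F^p}\Pi_S)$, and it is an equality only if $H_\sigma$ preserves $S$.

By Schur's lemma, the average of the $H_\sigma$ is a scalar on $W$ and zero on $\gs_0$. Averaging the inequality proves semistability of both bundles. If $\mathcal S\subset\gs$ has slope zero, then $S$ is preserved by every $\operatorname{ad}\sigma$. By (b) it is then an ideal of the simple algebra $\gs_0$.
\end{proof}

\noindent{\it Proof of Theorem \ref{BP}.}
Fix one of the partitions in (a). By Theorem \ref{large}, for every large $N$ there is a free curve $f$ of class $N\alpha$ with $H^1(f^*\gs)=0$.

We first make the cover connected. By Theorem \ref{main} there is a free curve on which both $\W$ and the bundle $\W_{\rm st}$ of the standard representation are semistable. Glue it to $f$, after making both curves typical. By \eqref{two}, the vanishing of $H^1(f^*\gs)$ persists, and $f^*\W_{\rm st}$ acquires only summands of negative degree. The latter means that the cover is connected. This step increases $N$ by a constant.

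A general deformation of $f$ is transversal to $\Delta$. It gives a cover with $2N$ branch points, of genus $N-d+1$. The Hurwitz space is irreducible, so it suffices to show that $W_C=f^*\W$ is balanced. This is clear if $\lambda$ is not self-conjugate.

In the self-conjugate case the form on $W_C$ takes values in $\OO(-N)$. Write
$$W_C=\bigoplus_{j=1}^r\OO(c_j-N/2),\qquad c_1\ge\cdots\ge c_r,\qquad c_j=-c_{r+1-j}.$$
If the form is skew, then $H^1(f^*\gs)=0$ gives $2c_r\ge-1$, so $W_C$ is balanced. If it is symmetric, we get $c_{r-1}+c_r\ge-1$. The only unbalanced possibility is then that $N$ is even and $(c_j)=(1,0,\ldots,0,-1)$.

To exclude it, note that for even $N$ the bundle $W_C(N/2-1)$ has a nondegenerate symmetric form with values in $\omega_{\PP^1}$. By Mumford's theorem \cite{Mum}, the parity of
$$h^0(W_C(N/2-1))=\sum_{c_j>0}c_j$$
is constant on the Hurwitz space. We compute it on the pull-back, under a general double cover of $\PP^1$, of a connected cover with $N$ branch points. Let $c_j'$ be the corresponding numbers for that cover, so that $c_j=2c_j'$. If the $c'_j$ are integers, the sum is even. Otherwise it has $r/2$ odd terms, and it is even because $r$ is divisible by $4$. The exceptional splitting has sum $1$, so it does not occur. \qed

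\medskip

\noindent{\bf Remark.} The same proof shows that $W_C$ is balanced for a general cover of large genus whenever $\lambda$ is neither a hook nor self-conjugate. For an arbitrary $\lambda$, Theorem \ref{main} and Lemma \ref{stab} show that $W_C$ is semistable for a general cover whose number of branch points is sufficiently divisible.

\begin{thebibliography}{99}

\bibitem{BK} V.~Balaji, J.~Koll\'ar, {\it Holonomy groups of stable vector bundles}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem{Ber} M.~Berger, {\it Sur les groupes d'holonomie homog\`ene des vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes}, Bull. Soc. Math. France 83 (1955).

\bibitem{BP} G.~Bujokas, A.~Patel, {\it Invariants of a general branched cover of $\PP^1$}, Int. Math. Res. Not. (2021).

\bibitem{CVZ} W.~Castryck, F.~Vermeulen, Y.~Zhao, {\it Scrollar invariants, syzygies and representations of the symmetric group}, J. Reine Angew. Math. 796 (2023).

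\bibitem{FW} G.~Faltings, G.~W\"ustholz, {\it Diophantine approximations on projective spaces}, Invent. Math. 116 (1994).

\bibitem{Kob} S.~Kobayashi, {\it Differential geometry of complex vector bundles}, Princeton University Press, 1987.

\bibitem{K} J.~Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{LRT} B.~Lehmann, E.~Riedl, S.~Tanimoto, {\it Restricted tangent bundles for general free rational curves}, Int. Math. Res. Not. (2023).

\bibitem{Mar} I.~Marin, {\it L'alg\`ebre de Lie des transpositions}, J. Algebra 310 (2007).

\bibitem{MR} V.~B.~Mehta, A.~Ramanathan, {\it Semistable sheaves on projective varieties and their restriction to curves}, Math. Ann. 258 (1982).

\bibitem{Mio} L.~Mioranci, {\it Restricted tangent bundle of rational curves on projective hypersurfaces}, preprint, 2025.

\bibitem{Mum} D.~Mumford, {\it Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).

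\bibitem{PRT} A.~Patel, E.~Riedl, D.~Tseng, {\it Moduli of linear slices of high degree smooth hypersurfaces}, Algebra Number Theory 18 (2024).

\bibitem{P} A.~Polishchuk, {\it Massey products on cycles of projective lines and trigonometric solutions of the Yang--Baxter equations}, in: Algebra, arithmetic, and geometry, Vol.~II, Progr. Math. 270, Birkh\"auser, 2009.

\bibitem{Ran} Z.~Ran, {\it The degree of the divisor of jumping rational curves}, Q. J. Math. 52 (2001).

\end{thebibliography}

\end{document}
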